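\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\def\wt{{\rm wt}}
\def\C{{\mathbb C}}
\def\Z{{\mathbb Z}}
\def\1{{\bf 1}}
\def\Hi{{\mathcal H}^{\infty}}
\def\A{{\mathcal A}}
\def\F{{\mathcal F}}
\def\pf{\noindent {\em Proof \, \,}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}

\begin{document}
\begin{center}
{\Large {\bf Strong locality of strongly finitely generated unitary vertex operator algebras}}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove that every strongly finitely generated simple unitary vertex operator algebra is energy-bounded and strongly local, and hence generates a conformal net. This establishes the conjecture of Carpi, Kawahigashi, Longo and Weiner for all such algebras, rational or not. The same holds for any simple unitary vertex operator algebra generated by strongly finitely generated unitary subalgebras. The main estimate says that, on states of energy at most $N$, a field of weight $h$ has norm $O(N^h)$ at each point of the circle, uniformly over all irreducible unitary modules.

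2020MSC: 17B69, 81T05, 81T40
\end{abstract}

\section{Introduction}

A unitary chiral conformal field theory can be described by a unitary vertex operator algebra \cite{DL} or by a conformal net of von Neumann algebras on the circle. Carpi, Kawahigashi, Longo and Weiner \cite{CKLW} constructed a net $\A_V$ from a simple unitary vertex operator algebra $V$ under two analytic conditions. First, the modes of $V$ must satisfy polynomial energy bounds, so that vertex operators can be smeared with smooth functions. Second, fields smeared in disjoint intervals must generate commuting von Neumann algebras. An algebra with both properties is called strongly local. It is conjectured in \cite[Section 8]{CKLW} that every simple unitary vertex operator algebra is strongly local. The passage from nets back to vertex operator algebras is treated in \cite{CKLW} and \cite{HT}.

The classical route to strong locality uses energy bounds that are linear in $L(0)$. It applies to algebras generated by weight one vectors and Virasoro vectors, and to their unitary subalgebras \cite{CKLW}. Extensions of such algebras were studied in \cite{G}, \cite{CGGH} and \cite{CT}. Fields of weight greater than two do not satisfy linear bounds. Carpi, Tanimoto and Weiner \cite{CTW} introduced local energy bounds to overcome this, and proved that the unitary $W_3$-algebras are strongly local. The recent preprint \cite{O} treats all strongly rational unitary vertex operator algebras, for which it also obtains complete rationality of the net and an equivalence of representation categories.

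In this paper we assume only that $V$ is strongly finitely generated. We prove a sharp bound for the fields of $V$ (Theorem~\ref{th-point}), deduce local energy bounds from it (Theorem~\ref{th-local}), and conclude that $V$ is strongly local (Theorem~\ref{th-main}). Neither rationality nor $C_2$-cofiniteness nor any explicit operator product expansion is used. In particular, every unitary principal $W$-algebra generates a conformal net, for any simple Lie algebra and any central charge. The proof also covers algebras generated by any family of strongly finitely generated unitary subalgebras, and all unitary subalgebras of these. We do not settle the conjecture outside this class, and we do not study the representations of $\A_V$.

The proof of the main estimate resembles the method by which Jiang and Lin \cite{JL} controlled the Zhu algebra of a commutant. They find a spanning set of monomials in finitely many generators, removing unwanted modes through commutators with Virasoro modes \cite[Lemma 3.5]{JL}. An induction on the weight then reduces the zero mode of any vector to the zero modes of the generators \cite[Theorem 3.6]{JL}. Our argument has two similar steps, with operator norms in place of membership in a subalgebra.

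Fix an energy $N$, and let $\Lambda\geq 1$ be the least number such that each generator of weight $h$ has size at most $(\Lambda N)^h$ on states of energy at most $N$. The spanning set extends this bound to all fields. Unitarity bounds the nonzero modes of a generator by their commutators, as in the classical estimates for the Virasoro algebra \cite{GW}, \cite{BS} and in \cite{CTW}. A commutator with one Virasoro mode then bounds the zero mode. Commutators have lower weight than products, so this gains a factor $\Lambda^{-1}$, and $\Lambda$ must be bounded independently of $N$.

To localize the estimate we let a positive vector field degenerate to one supported in an interval. This idea is taken from \cite{CTW}, where it is applied to primary fields whose zero mode is bounded by a multiple of $(L(0)+1)^{h-1}$. We do not need that bound. Our estimate is invariant under rescaling, and this is enough.

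Section 2 collects the definitions and the known results that we use. The bound on fields is proved in Section 3, the local energy bounds in Section 4, and strong locality in Section 5.

\section{Preliminaries}

Let $V=(V,Y,\1,\omega)$ be a vertex operator algebra of central charge $c$, and write $Y(a,z)=\sum_n a_nz^{-n-1}$. For $a$ of weight $h$ put $a(n)=a_{n+h-1}$. Thus $a(n)$ lowers weights by $n$, and $L(n)=\omega(n)$. For homogeneous $u$ and $k\geq 0$, the commutator and iterate formulas on any module read
\begin{equation}\label{comm}
[a(m),u(n)]=\sum_{j\geq 0}\binom{m+h-1}{j}(a_ju)(m+n),
\end{equation}
\begin{equation}\label{iter}
(a_{-k-1}u)(l)=\sum_{n\leq -h}\binom{-n-h}{k}a(n)u(l-n)+\sum_{n>-h}\binom{-n-h}{k}u(l-n)a(n).
\end{equation}

\begin{defn}
$V$ is {\em unitary} if it has a scalar product with $(\1|\1)=1$ and an antilinear involutive automorphism $\Theta$ such that $(\Theta\,\cdot\,|\,\cdot\,)$ is an invariant bilinear form. A quasi-primary vector $a$ of weight $h$ is {\em Hermitian} if $\Theta a=(-1)^ha$. An ordinary $V$-module is {\em unitary} if it has a scalar product for which $a(n)^*=a(-n)$ for all Hermitian $a$. A {\em unitary subalgebra} of $V$ is a vertex subalgebra stable under $\Theta$ and $L(1)$.
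\end{defn}

From now on $V\neq\C\1$ is simple and unitary. We use the following facts from \cite[Section 5]{CKLW}. We have $V_0=\C\1$ and $c>0$. The algebra $V$ is a unitary module over itself, and unitary modules have nonnegative weights. A unitary subalgebra $U$ is a simple unitary vertex operator algebra. Its conformal vector $\omega^U$ is Hermitian, and $\omega^U(n)=L(n)$ on $U$ for $n\geq -1$. We denote its central charge by $c_U$.

\begin{defn}
A set $S$ of homogeneous vectors of positive weight {\em strongly generates} $U$ if $U$ is spanned by the monomials
$$a^1_{-n_1}\cdots a^r_{-n_r}\1,\qquad r\geq 0,\quad a^i\in S,\quad n_i\geq 1.$$
If $S$ can be chosen finite, $U$ is {\em strongly finitely generated}.
\end{defn}

\begin{lem}\label{l-gen}
A strongly finitely generated unitary subalgebra $U\neq\C\1$ of $V$ is strongly generated by $\omega^U$ and finitely many Hermitian primary vectors.
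\end{lem}

\pf Let $U_+=\bigoplus_{h>0}U_h$, and let $C_1(U)$ be spanned by $L(-1)U$ and the vectors $u_{-1}v$ with $u,v\in U_+$. A set of homogeneous vectors strongly generates $U$ exactly when it spans $U_+$ modulo $C_1(U)$ (see \cite{L}). In particular $U_+/C_1(U)$ is finite-dimensional. By unitarity, $U$ is a direct sum of highest weight modules for the Virasoro algebra of $\omega^U$. So $U_+$ is spanned by primary vectors and by vectors $\omega^U(-n)v$ with $n\geq 1$, and the latter lie in $C_1(U)+\C\omega^U$. The primary vectors of a given weight form a $\Theta$-stable space, which is therefore spanned by Hermitian vectors. \qed

\vskip 0.3cm
We identify the circle with ${\mathbb R}/2\pi\Z$. For a function $g$ on it, write $\hat g(n)=\frac1{2\pi}\int ge^{-in\theta}d\theta$, and let $\|g\|_p$ be its $L^p$-norm for the measure $d\theta/2\pi$. Put $Y(a,g)=\sum_n\hat g(n)a(n)$ and $T(g)=Y(\omega,g)$.

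\begin{defn}
A vector $a$ is {\em energy-bounded} if there are constants $C$ and $k$ such that
$$\|a(n)\xi\|\leq C(|n|+1)^k\|(L(0)+1)^k\xi\|\qquad (n\in\Z,\ \xi\in V).$$
We call $V$ energy-bounded if all its homogeneous vectors are.
\end{defn}

Let ${\mathcal H}$ be the completion of $V$, and $\Hi$ the space of smooth vectors for $L(0)$. Suppose $V$ is energy-bounded and $g$ is smooth. Then $Y(a,g)$ is closable, and $\Hi$ is an invariant core for its closure. Fields smeared with functions of disjoint supports commute on $\Hi$. For Hermitian $a$, the operators $Y(a,g)$ and $Y(a,\bar g)$ are formally adjoint on $\Hi$. All this is in \cite[Section 6]{CKLW}.

For $\F\subseteq V$ and an open interval $I$, let $\A_{\F}(I)$ be the smallest von Neumann algebra with which the closures of all $Y(a,g)$, with $a\in\F$ and ${\rm supp}\,g\subset I$, are affiliated.

\begin{defn}
$V$ is {\em strongly local} if it is energy-bounded and $\A_V(I_1)$ commutes with $\A_V(I_2)$ for all disjoint intervals $I_1,I_2$.
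\end{defn}

The next theorem combines Proposition 6.1 and Theorems 8.1, 6.8 and 7.1 of \cite{CKLW}.

\begin{theorem}\label{th-cklw}
Let $\F$ be a set of quasi-primary vectors generating $V$.

(1) If all vectors of $\F$ are energy-bounded, then so is $V$.

(2) If moreover $\A_{\F}(I_1)$ commutes with $\A_{\F}(I_2)$ for all disjoint intervals $I_1,I_2$, then $V$ is strongly local.

(3) If $V$ is strongly local, then $\A_V$ is an irreducible conformal net, and every unitary subalgebra of $V$ is strongly local.
\end{theorem}

We also need diffeomorphism covariance; see \cite{GW}, \cite{TL}, \cite{FH} and \cite[Proposition 6.4]{CKLW}. For an orientation preserving diffeomorphism $\gamma$ of the circle and an integer $h$, define $\gamma_hg$ by
$$(\gamma_hg)(\gamma(\theta))=\gamma'(\theta)^{h-1}g(\theta).$$
Let $\{\gamma\}=\gamma'''/\gamma'-\frac32(\gamma''/\gamma')^2$ be the Schwarzian derivative.

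\begin{theorem}\label{th-diff}
Let $V$ be energy-bounded. There is a projective unitary representation $\gamma\mapsto R(\gamma)$ on ${\mathcal H}$ preserving $\Hi$, with the following properties.

(1) For real smooth $f$, the operator $T(f)$ is essentially self-adjoint on $\Hi$, and $e^{itT(f)}$ represents the flow of the vector field $f\partial_\theta$.

(2) If $a$ is primary of weight $h$, then $R(\gamma)Y(a,g)R(\gamma)^*=Y(a,\gamma_hg)$.

(3) $R(\gamma)T(g)R(\gamma)^*=T(\gamma_2g)+r(\gamma,g)$, where
$$r(\gamma,g)=\frac{c}{24}\big(\hat g(0)-\widehat{\gamma_2g}(0)\big)-\frac{c}{24\pi}\int_0^{2\pi}g\,\{\gamma\}\,d\theta .$$
\end{theorem}

\section{Bounds for the fields of $U$}

In this section $U$ is a strongly finitely generated unitary subalgebra of $V$, and $S$ is a generating set as in Lemma~\ref{l-gen}. Fix an irreducible unitary $V$-module $M$ and a real number $N\geq 1$. Let $P_t$ be the orthogonal projection of $M$ onto the sum of its weight spaces of weight at most $t$, and put $P=P_N$. The space $PM$ is finite-dimensional, and $Pv(n)P=0$ for $|n|>N$. For homogeneous $v\in V$ define
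$$\Phi(v)=\sum_nPv(n)P,\qquad \mu_N(v)=\|\Phi(v)\|,\qquad \nu_N(v)=\sup_{|w_n|\leq 1}\Big\|\sum_nw_nPv(n)P\Big\|.$$
Let $\Lambda$ be the least number such that $\Lambda\geq 1$ and
\begin{equation}\label{Lambda}
\nu_N(a)\leq(\Lambda N)^{\wt a}\qquad(a\in S).
\end{equation}
It exists because $S$ is finite. Throughout the section, $C$ denotes constants that may depend on $V$, on $S$ and on the vector being estimated, but never on $M$, $N$ or $\Lambda$.

\begin{lem}\label{l-smear}
For homogeneous $v$ and smooth $g$ we have $\|PY(v,g)P\|\leq\|g\|_1\,\mu_N(v)$. In particular $\|Pv(n)P\|\leq\mu_N(v)$ for all $n$.
\end{lem}

\pf We have $e^{i\theta L(0)}v(n)e^{-i\theta L(0)}=e^{-in\theta}v(n)$. Hence
$$PY(v,g)P=\frac1{2\pi}\int_0^{2\pi}g(\theta)\,e^{i\theta L(0)}\Phi(v)e^{-i\theta L(0)}\,d\theta ,$$
and both statements follow. \qed

\vskip 0.3cm
The following lemma is the quantitative counterpart of \cite[Theorem 3.6]{JL}.

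\begin{lem}\label{l-span}
For every homogeneous $v\in U$ we have $\mu_N(v)\leq C(\Lambda N)^{\wt v}$.
\end{lem}

\pf We use induction on $\wt v$, starting from $\mu_N(\1)\leq1$. Since $S$ strongly generates $U$, we may assume that $v=a_{-k-1}u$, where $a\in S$ has weight $h$, $k\geq 0$, and $u\in U$ is homogeneous. Put $b_n=\binom{-n-h}{k}$. In the second sum of (\ref{iter}), use (\ref{comm}) to move the finitely many modes $a(n)$ with $-h<n<0$ to the left. This gives
$$v(l)=\sum_{n<0}b_n\,a(n)u(l-n)+\sum_{n\geq 0}b_n\,u(l-n)a(n)+\sum_{j\geq0}d_j\,(a_ju)(l),$$
where $d_j=-\sum_{-h<n<0}b_n\binom{n+h-1}{j}$ does not depend on $l$.

For $n<0$ we have $Pa(n)=Pa(n)P$, and for $n\geq0$ we have $a(n)P=Pa(n)P$. So multiplying by $P$ on both sides and summing over $l$, we get
$$\Phi(v)=A^-\Phi(u)+\Phi(u)A^++\sum_{j\geq 0}d_j\Phi(a_ju),$$
where $A^-=\sum_{n<0}b_nPa(n)P$ and $A^+=\sum_{n\geq0}b_nPa(n)P$. Since $|b_n|\leq CN^k$ for $|n|\leq N$, (\ref{Lambda}) gives $\|A^{\pm}\|\leq C(\Lambda N)^{h+k}$. The vectors $u$ and $a_ju$ have smaller weight than $v$, and $\wt v=h+k+\wt u$. As $\Lambda N\geq1$, the inductive hypothesis gives the result. \qed

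\vskip 0.3cm
We now estimate the generators by their commutators. Let $a\in S$ have weight $h$. Apply (\ref{comm}) to $[a(m),a(-n)]$ and to $-[a(-n),a(m)]$, and take the average. The terms with $j=0$ cancel, and we obtain
\begin{equation}\label{sym}
[a(m),a(-n)]=\frac12\sum_{j=1}^{2h-1}\left\{\binom{h-1+m}{j}-\binom{h-1-n}{j}\right\}(a_ja)(m-n).
\end{equation}
The vector $a_ja$ has weight $2h-1-j$. So for $j\geq1$ and $1\leq K\leq 2N$, Lemma~\ref{l-span} gives
\begin{equation}\label{gain}
K^j\mu_N(a_ja)\leq CK(\Lambda N)^{2h-2}.
\end{equation}

\begin{lem}\label{l-block}
Let $a\in S$ have weight $h$, let $K$ be an integer with $1\leq K\leq N$, and let
$$A=\sum_{K\leq m<2K}w_ma(m),\qquad |w_m|\leq1 .$$
Then $\|AP\|\leq C(NK)^{1/2}(\Lambda N)^{h-1}$, with $C$ independent of $K$ and of the $w_m$.
\end{lem}

\pf With all sums taken over $K\leq m<2K$, put
$$p=\sum w_me^{im\theta},\qquad p_j^{\pm}=\sum w_m\binom{h-1\pm m}{j}e^{im\theta}.$$
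Since $A^*=\sum\bar w_ma(-m)$, formula (\ref{sym}) says that
$$[A,A^*]=\frac12\sum_{j=1}^{2h-1}Y\big(a_ja,\ p_j^+\,\bar p-p\,\overline{p_j^-}\big).$$
By Parseval's identity, $\|p\|_2\leq K^{1/2}$ and $\|p_j^\pm\|_2\leq CK^{j+1/2}$. So the function in the $j$-th term has $L^1$-norm at most $CK^{j+1}$. By Lemma~\ref{l-smear} and (\ref{gain}),
$$B:=\|P[A,A^*]P\|\leq CK^2(\Lambda N)^{2h-2}.$$

The operator $A$ lowers weights by at least $K$. Hence $AP_t=P_{t-K}AP_t$, and taking adjoints gives $\|AP_t\|\leq\|A^*P_{t-K}\|$. For $t\leq N$ and $\xi\in P_{t-K}M$ we have
$$\|A^*\xi\|^2=\|A\xi\|^2+(\xi|[A,A^*]\xi)\leq\|A\xi\|^2+B\|\xi\|^2 .$$
Therefore $\|AP_t\|^2\leq\|AP_{t-K}\|^2+B$ for $t\leq N$. Also $AP_t=0$ for $t<K$, because the weights of $M$ are nonnegative. Iterating from $t=N$, we find $\|AP\|^2\leq(N/K)B$, as required. \qed

\vskip 0.3cm
The zero mode does not lower weights, so this argument does not reach it. We trade it for a high mode by means of the Virasoro algebra.

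\begin{lem}\label{l-zero}
If $a\in S$ has weight $h$, then $\|a(0)P\|\leq CN(\Lambda N)^{h-1}$.
\end{lem}

\pf Let $m=\lfloor N\rfloor+1$, so that $m\leq 2N$ and $L(m)P=a(m)P=0$. By (\ref{comm}),
$$[L(m),a(-m)]=hm\,a(0)+\frac{c_a}{12}(m^3-m),$$
where $c_a=0$ if $a$ is primary and $c_a=c_U$ if $a=\omega^U$. So for unit vectors $\xi,\eta\in PM$,
\begin{equation}\label{trade}
hm\,(\eta|a(0)\xi)=(L(-m)\eta|a(-m)\xi)-\frac{c_a}{12}(m^3-m)(\eta|\xi).
\end{equation}
The Virasoro relations give
$$\|L(-m)\eta\|^2=2m(\eta|L(0)\eta)+\frac{c}{12}(m^3-m)\leq CN^3 .$$
By (\ref{sym}), Lemma~\ref{l-smear} and (\ref{gain}) with $K=m$,
$$\|a(-m)\xi\|^2=(\xi|[a(m),a(-m)]\xi)\leq CN(\Lambda N)^{2h-2}.$$
Thus the first term on the right of (\ref{trade}) is at most $CN^2(\Lambda N)^{h-1}$ in absolute value. The second term occurs only when $h=2$, and then it obeys the same bound. Dividing by $hm$ proves the lemma. \qed

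\vskip 0.3cm
These estimates combine into the main result of the section.

\begin{theorem}\label{th-point}
Let $U$ be a strongly finitely generated unitary subalgebra of $V$, and let $v\in U$ have weight $h$. There is a constant $C$ such that
$$\Big\|\sum_nP_N\,v(n)\,P_N\Big\|\leq CN^h$$
for all $N\geq1$ and all irreducible unitary $V$-modules $M$.
\end{theorem}

\pf Let $a\in S$ and $|w_n|\leq1$. Split $\sum_{n\geq1}w_nPa(n)P$ into the blocks $K\leq n<2K$, where $K=1,2,4,\dots$ and $K\leq N$. The sum of $(NK)^{1/2}$ over these $K$ is at most $4N$. So by Lemma~\ref{l-block} the positive modes contribute at most $CN(\Lambda N)^{\wt a-1}$. The negative modes satisfy the same bound, by taking adjoints, and so does the zero mode, by Lemma~\ref{l-zero}. Since $S$ is finite, there is a single constant $C_0$ with
$$\nu_N(a)\leq C_0\Lambda^{-1}(\Lambda N)^{\wt a}\qquad(a\in S).$$
If $\Lambda>1$, then by minimality (\ref{Lambda}) is an equality for some $a\in S$, and hence $\Lambda\leq C_0$. So $\Lambda\leq\max(1,C_0)$ for all $M$ and $N$. The theorem now follows from Lemma~\ref{l-span}. \qed

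\begin{cor}\label{c-energy}
Let $v\in U$ have weight $h$. On every irreducible unitary $V$-module $M$,
$$\|v(n)\xi\|\leq C(|n|+1)^h\|(L(0)+1)^h\xi\|\qquad(n\in\Z,\ \xi\in M),$$
with $C$ independent of $M$. In particular, if $M$ has lowest weight $\lambda$, the class of $v$ in the Zhu algebra acts on $M_\lambda$ with norm at most $C(\lambda+1)^h$.
\end{cor}

\pf If $\xi$ has weight $t$, apply Lemma~\ref{l-smear} and Theorem~\ref{th-point} with $N=(t+1)(|n|+1)$. The general case follows because $v(n)$ maps distinct weight spaces to orthogonal subspaces. \qed

\begin{remark}
The exponent in Theorem~\ref{th-point} cannot be lowered. If $v$ is a quasi-primary unit vector of weight $h\geq1$, then $\|v(-n)\1\|^2=\binom{n+h-1}{2h-1}$ for $n\geq h$. So for $M=V$ and integers $N\geq h$ we have $\|\Phi(v)\1\|^2=\binom{N+h}{2h}$.
\end{remark}

\section{Local energy bounds}

From here on we take $M=V$, and in this section we assume that $V$ is energy-bounded.

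\begin{defn}
A vector $a\in V$ of weight $h$ is {\em tame} if there is a constant $C$ such that $\mu_N(a)\leq CN^h$ for all $N\geq1$.
\end{defn}

Tameness gives an estimate that is invariant under rescaling.

\begin{lem}\label{l-scale}
Let $a$ be tame of weight $h$. There is a constant $C$ such that, for all $\beta\geq1$, all smooth $g$ and all $\xi\in\Hi$,
$$\|Y(a,g)\xi\|\leq C\sum_{k=0}^{h+1}\beta^{h-k}\|g^{(k)}\|_1\cdot\big\|(1+L(0)/\beta)^{2h+2}\xi\big\| .$$
\end{lem}

\pf Put $D=1+L(0)/\beta$ and $s=h+1$. Let $Q_0=P_\beta$, and let $Q_j=P_{2^j\beta}-P_{2^{j-1}\beta}$ for $j\geq1$. Then $\|D^{-s}Q_j\|\leq2^{-s(j-1)}$. By Lemma~\ref{l-smear} with $N=2^{j+l}\beta$,
$$\|Q_lY(a,g)Q_j\|\leq C\|g\|_1(2^{j+l}\beta)^h .$$
Since $s>h$, summation over $j$ and $l$ yields
\begin{equation}\label{two}
\|D^{-s}Y(a,g)D^{-s}\|\leq C\beta^h\|g\|_1 .
\end{equation}
On $\Hi$ we have $[L(0),Y(a,g)]=Y(a,ig')$. Commuting $D^s$ past $Y(a,g)$, we obtain
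$$Y(a,g)\xi=\sum_{k=0}^s\binom sk\beta^{-k}\,D^{-s}Y(a,i^kg^{(k)})D^{-s}\,D^{2s-k}\xi .$$
Now apply (\ref{two}) to each term, and use $D\geq1$. \qed

\vskip 0.3cm
We can therefore replace $L(0)$ by the energy contained in an interval.

\begin{theorem}\label{th-local}
Let $a$ be tame of weight $h$, and assume that $a$ is primary or $a=\omega$. Let $g$ be a smooth function supported in an open interval $I$. Choose a smooth function $\phi$ supported in $I$, with $0\leq\phi\leq1$ and $\phi=1$ on an open interval $J\supset{\rm supp}\,g$. Put
$$\kappa=\frac{c}{12\pi}\int_0^{2\pi}\phi'^2\,d\theta,\qquad H=T(\phi^2)+\kappa+1 .$$
Then $H\geq1$, and there is a constant $C$ such that
$$\|Y(a,g)\xi\|\leq C\|H^{2h+2}\xi\|\qquad(\xi\in\Hi).$$
\end{theorem}

\pf For $0<\epsilon<1$ put
$$f=(1-\epsilon)\phi^2+\epsilon,\qquad \beta=\frac1{2\pi}\int_0^{2\pi}\frac{d\theta}{f}.$$
Then $0<f\leq1$, $f=1$ on $J$, and $\beta\geq1$. Let $\gamma$ be a diffeomorphism with $\gamma'=1/(\beta f)$, and write $R=R(\gamma)$. Then $\gamma_2f=1/\beta$ and $f\{\gamma\}=-f''+f'^2/(2f)$. By Theorem~\ref{th-diff} (3),
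$$R\,T(f)R^*=L(0)/\beta+r,\qquad r=\frac c{24}\big(\hat f(0)-\beta^{-1}\big)-\frac c{48\pi}\int_0^{2\pi}\frac{f'^2}{f}\,d\theta .$$
The Cauchy--Schwarz inequality gives $\hat f(0)\geq\beta^{-1}$, and clearly $f'^2/f\leq4\phi'^2$. Hence $r\geq-\kappa$; this is the energy inequality of \cite{FH}. Put $H_\epsilon=T(f)+\kappa+1$. Then $RH_\epsilon R^*$ equals $1+L(0)/\beta$ plus a nonnegative constant. It follows that $H_\epsilon\geq1$ and
\begin{equation}\label{compare}
\big\|(1+L(0)/\beta)^{2h+2}R\xi\big\|\leq\|H_\epsilon^{2h+2}\xi\|\qquad(\xi\in\Hi).
\end{equation}

On $J$ the map $\gamma$ is affine with slope $1/\beta$. So $\gamma_hg$ is obtained from $g$ by a translation, a contraction of the variable by the factor $\beta$, and multiplication by $\beta^{1-h}$. Consequently
\begin{equation}\label{cancel}
\beta^{h-k}\|(\gamma_hg)^{(k)}\|_1=\|g^{(k)}\|_1\qquad(k\geq0).
\end{equation}
By Theorem~\ref{th-diff}, $R\,Y(a,g)R^*=Y(a,\gamma_hg)+r'$, where $r'=0$ if $a$ is primary. If $a=\omega$, then $r'=\frac c{24}(1-\beta^{-2})\hat g(0)$, because $\{\gamma\}=0$ on $J$. In both cases $|r'|\leq c\|g\|_1/24$. Apply Lemma~\ref{l-scale} to $\gamma_hg$ and $R\xi$. By (\ref{compare}) and (\ref{cancel}),
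$$\|Y(a,g)\xi\|\leq C\sum_{k=0}^{h+1}\|g^{(k)}\|_1\cdot\|H_\epsilon^{2h+2}\xi\|,$$
with $C$ independent of $\epsilon$.

On $\Hi$ we have $H_\epsilon=H+\epsilon\,T(1-\phi^2)$. So for fixed $\xi\in\Hi$, the vectors $H_\epsilon\xi$ and $H_\epsilon^{2h+2}\xi$ are polynomials in $\epsilon$. Letting $\epsilon\to0$ proves both assertions. \qed

\section{Strong locality of $V$}

We first show that local energy bounds turn commutativity on $\Hi$ into commutativity of von Neumann algebras.

\begin{lem}\label{l-commute}
Let $V$ be energy-bounded, and let $I_1,I_2$ be disjoint intervals. For $i=1,2$ let $a^i$ be a tame Hermitian vector which is primary or equal to $\omega$, and let $g_i$ be a smooth function supported in $I_i$. Then the closures of $Y(a^1,g_1)$ and $Y(a^2,g_2)$ are affiliated with commuting von Neumann algebras.
\end{lem}

\pf Let $H_i\geq1$ be the self-adjoint closure of the operator that Theorem~\ref{th-local} attaches to $g_i$ and $I_i$. The same operator serves for $\bar g_i$. Fix an integer $k\geq2\max(\wt a^1,\wt a^2)+2$.

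The unitaries $e^{itH_2}$ preserve $\Hi$, and they represent diffeomorphisms that are the identity on $I_1$. By Theorem~\ref{th-diff} they commute with $H_1$, and with $Y(a^1,g)$ for every $g$ supported in $I_1$. The same is true with the indices exchanged. In particular $H_1$ and $H_2$ commute strongly.

The subspace $H_1^kH_2^k\Hi$ is dense. Indeed, it is invariant under the groups $e^{itH_1}$ and $e^{itH_2}$. Its closure is therefore invariant under the bounded operator $H_1^{-k}H_2^{-k}$, and so contains $\Hi$. In the same way $H_i^k\Hi$ is dense. Since $H_i^k\geq1$, this means that $\Hi$ is a core for $H_i^k$.

Let $g\in\{g_i,\bar g_i\}$. By Theorem~\ref{th-local} there is a unique bounded operator $X_i(g)$ with
\begin{equation}\label{X}
X_i(g)H_i^k\xi=Y(a^i,g)\xi\qquad(\xi\in\Hi).
\end{equation}
By uniqueness, $X_1(g)$ commutes with $e^{itH_2}$, and $X_2(g)$ commutes with $e^{itH_1}$. Now let $g\in\{g_1,\bar g_1\}$, $\tilde g\in\{g_2,\bar g_2\}$ and $\xi\in\Hi$. Since $Y(a^2,\tilde g)$ preserves $\Hi$ and commutes there with $H_1$,
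$$X_1(g)X_2(\tilde g)H_1^kH_2^k\xi=X_1(g)H_1^k\,Y(a^2,\tilde g)\xi=Y(a^1,g)Y(a^2,\tilde g)\xi .$$
The right side does not depend on the order of the two fields. By symmetry and density, $X_1(g)$ commutes with $X_2(\tilde g)$.

Put $Z_i(g)=H_i^{-k}X_i(g)$. For $\xi,\eta\in\Hi$ we have
$$(H_i^k\eta|Z_i(g)H_i^k\xi)=(\eta|Y(a^i,g)\xi),$$
so $Z_i(g)^*=Z_i(\bar g)$. Let ${\mathcal B}_i$ be the von Neumann algebra generated by the self-adjoint set $\{H_i^{-1},Z_i(g_i),Z_i(\bar g_i)\}$. By the preceding paragraph, ${\mathcal B}_1$ and ${\mathcal B}_2$ commute.

Let $E_n\in{\mathcal B}_i$ be the spectral projection of $H_i$ for $[1,n]$. Then $X_i(g_i)$ is the strong limit of $(H_i^kE_n)Z_i(g_i)$, so it lies in ${\mathcal B}_i$. Hence every unitary in the commutant of ${\mathcal B}_i$ commutes with the operator $X_i(g_i)H_i^k$, defined on the domain of $H_i^k$. By (\ref{X}) and the core property, this operator has the same closure as $Y(a^i,g_i)$. That closure is therefore affiliated with ${\mathcal B}_i$. \qed

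\vskip 0.3cm
Our main theorem follows.

\begin{theorem}\label{th-main}
Let $V$ be a simple unitary vertex operator algebra. Suppose that $V$ is strongly finitely generated or, more generally, that it is generated by a family of strongly finitely generated unitary subalgebras. Then $V$ is energy-bounded and strongly local, and $\A_V$ is an irreducible conformal net. Every unitary subalgebra of $V$ is strongly local as well.
\end{theorem}

\pf For each $U\neq\C\1$ in the family, choose a generating set as in Lemma~\ref{l-gen}. Let $\F$ consist of $\omega$, the primary vectors in these sets, and the vectors $\omega^U-(c_U/c)\,\omega$. The last vectors are Hermitian and primary, since $L(1)\omega^U=0$ and $L(2)\omega^U=\frac12c_U\1$. The set $\F$ generates $V$.

Apply Theorem~\ref{th-point} and Corollary~\ref{c-energy}, with $M=V$, to each $U$ and to the subalgebra generated by $\omega$. They show that every vector of $\F$ is tame and energy-bounded. So $V$ is energy-bounded by Theorem~\ref{th-cklw} (1). By Lemma~\ref{l-commute}, the algebras $\A_{\F}(I_1)$ and $\A_{\F}(I_2)$ commute whenever $I_1$ and $I_2$ are disjoint. Parts (2) and (3) of Theorem~\ref{th-cklw} give the remaining statements. \qed

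\vskip 0.3cm
A $C_2$-cofinite vertex operator algebra of CFT type is strongly finitely generated \cite{L}. The $W$-algebra attached to a simple Lie algebra ${\mathfrak g}$ and a nilpotent element $f$ is strongly generated by $\dim{\mathfrak g}^f$ fields \cite{KW}. We thus obtain the following cases of the conjecture.

\begin{cor}
The following vertex operator algebras, and all their unitary subalgebras, are strongly local:

(1) every simple unitary $C_2$-cofinite vertex operator algebra;

(2) every simple $W$-algebra ${\mathcal W}_k({\mathfrak g},f)$ that is $\Z$-graded and unitary, and in particular every unitary principal $W$-algebra.
\end{cor}

\end{document}
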